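\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\head}[1]{\medskip\noindent{\bf\boldmath #1 }\nopagebreak[4]}
\newcommand{\qed}{\nopagebreak[4]\hfill\rule{2mm}{2.5mm}\medskip}
\newcommand{\eps}{\epsilon}
\newcommand{\zed}{\mathbb{Z}}
\newcommand{\half}{\mathbb{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\cross}{\operatorname{cr}}
\newcommand{\inv}{\operatorname{inv}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{\bf A prime geodesic theorem for\\ self--intersection numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
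Up to homeomorphism, a surface $S$ of genus $g$ with $n$ punctures and Euler characteristic $\chi<0$ carries finitely many closed curves with at most $k$ self--intersections.

We show that their number is asymptotic to
$C_S\,k^{(6g+n-8)/4}\exp(\pi\sqrt{2|\chi|k})$, and we express $C_S$ as an integral over moduli space involving the Selberg zeta function. A random such curve approximates the Liouville current of a random hyperbolic metric. For filling multicurves, this metric is distributed according to Weil--Petersson volume.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

Let $S$ be an oriented surface of genus $g$ with $n$ punctures and Euler characteristic $\chi<0$. A {\em curve} on $S$ is a primitive, nonperipheral homotopy class of unoriented loops; equivalently, it is a closed geodesic for a hyperbolic metric of finite area. Its {\em type} is its orbit under the mapping class group $\Mod(S)$, which we take to preserve the orientation and each puncture. Only finitely many types have a given self--intersection number $I(\gamma)$. Our aim is to estimate
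\[
 N(k)=|\{\text{types of curves $\gamma$ on $S$ with $I(\gamma)\le k$}\}| .
\]

No metric enters the definition of $N(k)$, but its growth involves all hyperbolic metrics at once. Let $\cM$ be the moduli space of $S$, of complex dimension $d=3g-3+n$, and let $dX$ be the Weil--Petersson volume form. Integrals over $\cM$ are taken in the orbifold sense, so they are halved when $(g,n)=(1,1)$ or $(2,0)$. The Selberg zeta function of $X\in\cM$,
\[
 Z_X(s)=\prod_{\text{curves }\beta}\ \prod_{j\ge0}\bigl(1-e^{-(s+j)\ell_X(\beta)}\bigr)^2 ,
\]
has a simple zero at $s=1$ \cite[Ch.~10]{Iw}. We set
\[
 \kappa(X)=Z_X'(1)/Z_X(2)>0 .
\]

\begin{theorem}[Curves]
\label{thm:main}
As $k\to\infty$, we have
\[
 N(k)\sim C_S\,k^{(6g+n-8)/4}\,e^{\pi\sqrt{2|\chi|k}},
\]
where
\[
 C_S=\frac{2^{g-2}\,(|\chi|/8)^{3|\chi|/4}}{(\pi^2|\chi|)^{d+1/2}}
 \int_{\cM}\sqrt{\kappa(X)}\,dX<\infty .
\]
\end{theorem}

For example, the triply--punctured sphere $X=\half/\Gamma(2)$ has no moduli and no mapping classes. The number of its closed geodesics with at most $k$ self--intersections is therefore asymptotic to
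\[
 \frac{\sqrt{\kappa(X)}}{2^{17/4}\,\pi}\cdot\frac{e^{\pi\sqrt{2k}}}{k^{5/4}} .
\]

\head{Multicurves.}
A {\em multicurve} is a finite sum of curves, which may cross and may be repeated. We extend the intersection number $i(\cdot,\cdot)$ bilinearly and put $I(\gamma)=i(\gamma,\gamma)/2$. A nonempty multicurve {\em fills} if it crosses every simple curve. Define $p(k)$ by
\[
 \sum_{k\ge0}p(k)\,q^k=\prod_{j\ge1}(1-q^j)^{-3|\chi|} .
\]

\begin{theorem}[Multicurves]
\label{thm:multi}
The number of types of filling multicurves with $I(\gamma)=k$ is asymptotic to
\[
 2^g\operatorname{vol}(\cM)\left(\frac{k}{\pi^2|\chi|}\right)^{d}p(k) .
\]
\end{theorem}

Thus multicurves in minimal position compute Weil--Petersson volumes, much as square--tiled surfaces compute the volumes of strata \cite{EO}.

\head{The shape of a random curve.}
Throughout the paper we write
\begin{equation}
\label{eq:scale}
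 T=\pi\sqrt{2|\chi|k}\qquad\text{and}\qquad\eps=\frac{T}{2k}=\frac{\pi^2|\chi|}{T} .
\end{equation}
Moduli space appears because a typical $\gamma$ draws a hyperbolic metric on $S$: there is an $X$ with $\eps\, i(\gamma,\beta)\approx\ell_X(\beta)$ for each curve $\beta$. In other words, the geodesic current $\eps\gamma$ is close to the Liouville current $L_X$.

\begin{theorem}[Equidistribution]
\label{thm:equi}
Let $f$ be a bounded, $\Mod(S)$--invariant function on geodesic currents that is continuous at each Liouville current. The average of $f(\eps\gamma)$ over the types of filling multicurves with $I(\gamma)=k$, and its average over the types of curves with $I(\gamma)\le k$, converge respectively to
\[
 \frac{\int_\cM f(L_X)\,dX}{\int_\cM dX}
 \qquad\text{and}\qquad
 \frac{\int_\cM f(L_X)\sqrt{\kappa(X)}\,dX}{\int_\cM\sqrt{\kappa(X)}\,dX} .
\]
\end{theorem}

\head{An exact formula.}
These results rest on an identity. Given a pants decomposition $P$, we will assign Dehn--Thurston coordinates
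$v(\gamma)=(n_\alpha,t_\alpha)_{\alpha\in P}\in\zed^{2d}$
to every multicurve, simple or not, with $n_\alpha=i(\gamma,\alpha)$. Call $v\in\zed^{2d}$ {\em admissible} if the $n_\alpha$ are positive and have even sum around each pair of pants.

\begin{theorem}[Exact enumeration]
\label{thm:exact}
For every admissible $v$ and every $k\ge0$, there are exactly $p(k)$ multicurves with $v(\gamma)=v$ and $I(\gamma)=k$.
\end{theorem}

The case $k=0$ is Dehn's classification of simple multicurves. Since the count does not depend on $v$, the vector $\eps v(\gamma)$ is uniformly distributed. In the limit it gives Fenchel--Nielsen coordinates for $X$, and this explains the Weil--Petersson measure.

As a check, when $|\chi|=1$ we have $p(k)=3,9,22,51$ for $k=1,2,3,4$. The table in \cite{CMP} lists $3,9,22,45$ geodesics on the triply--punctured sphere with these self--intersection numbers. The other six multicurves are the sums of two figure eights.

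\head{Question.}
Is the number of types of curves with {\em exactly} $k$ self--intersections asymptotic to $\eps N(k)$? For connected curves our argument gives only the cumulative count.

\head{Outline of the paper.}
In \S\ref{sec:exact} we build a random multicurve by choosing the number of strands that follow longer and longer paths. Each step is a random table with given row and column sums. The probabilities telescope, which proves Theorem \ref{thm:exact}. The most likely table obeys the same identity as the cross--ratio, so the multicurve approaches a Liouville current (\S\ref{sec:limit}).

In \S\ref{sec:surgery} and \S\ref{sec:short} we show that the multicurve is connected with probability asymptotic to $\sqrt{\pi\kappa(X)/4T}$. Its long components behave like the cycles of a random matching, and its short components produce the zeta function. Theorems \ref{thm:main}--\ref{thm:equi} follow in \S\ref{sec:types}. The Appendix contains the facts we need about random tables.

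\head{Notes and references.}
Bounds for $N(k)$ were given by Sapir \cite{Sa}. Aougab and Souto \cite{AS} showed, for closed surfaces, that $\log N(k)$ lies between two multiples of $\sqrt k$. With $i(\gamma,\gamma)=2k$, their lower bound is $(1-o(1))T$. Parlier \cite{Pa} encodes curves by partitions to bound the number of geodesics with bounded length and self--intersection number; on a surface with boundary his exponent is $\sqrt2\,T$. See also \cite{To}. Exact counts on the triply--punctured sphere are due to Chas, McMullen and Phillips \cite{CMP}, whose letters $x,y,z$ we borrow.

Reading crossings from the overlaps of words is classical \cite{CL}. Our tables come from Mallows' measure on permutations. Starr \cite{St} found that the limit shape of that measure solves Liouville's equation, and the use of $2\times2$ tables to identify it appears in \cite{SW}. The cycles of a random matching follow Ewens' law \cite{Ew} with parameter $1/2$. The unfolding in \S\ref{sec:types} follows Mirzakhani \cite{Mi}.

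\section{Background and notation}
\label{sec:background}

In this section we set up a coding of geodesics and define the coordinates $v(\gamma)$. The letters $c$ and $K$ denote positive constants that may change from line to line.

\head{Currents.}
Write $S=\half/\Gamma$. A {\em line} is an unoriented geodesic in $\half$; the space of lines does not depend on the metric chosen on $S$. A {\em current} is a locally finite, $\Gamma$--invariant measure on this space \cite{Bo}. Convergence is tested against continuous functions of compact support. A multicurve becomes a current by counting its lifts. The number $i(\mu,\mu')$ is the mass that $\mu\times\mu'$ gives to ordered pairs of crossing lines, modulo $\Gamma$. It is lower semicontinuous.

Each point $X$ of Teichm\"uller space has a Liouville current $L_X=dx\,dy/(x-y)^2$. The lines crossing a geodesic segment have measure equal to its length. Hence $i(L_X,\beta)=\ell_X(\beta)$, and
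\begin{equation}
\label{eq:LL}
 i(L_X,L_X)=\pi^2|\chi|=2\eps^2k .
\end{equation}
The lines crossing two given lines at distance $s>0$ have measure $2\log\coth(s/2)$.

A {\em box} is the set of lines joining two disjoint open intervals at infinity. If we cut each interval in two, a box falls into four smaller boxes, two of which cross one another. Let $B,C$ be the Liouville measures of these two, and $A,D$ the measures of the others. Each measure is the logarithm of a cross--ratio, and direct substitution gives
\begin{equation}
\label{eq:cross}
 (e^B-1)(e^C-1)=(1-e^{-A})(1-e^{-D}) .
\end{equation}
Here $A$ or $D$ is infinite when the intervals share an endpoint. For complementary intervals we obtain Bonahon's relation $e^{-B}+e^{-C}=1$.

\head{Paths and chains.}
Fix a pants decomposition $P$. It has $d$ {\em cuffs} and $|\chi|$ pairs of pants. In each pair of pants $Y$, draw three disjoint geodesics $x,y,z$, one joining each two ends of $Y$. They run out the cusps, spiral onto the cuffs, and cut $Y$ into two ideal triangles. Their lifts to $\half$ will be called {\em leaves}. The lifts of cuffs will again be called cuffs.

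The {\em itinerary} of a line is the ordered set of leaves and cuffs that it crosses. A {\em path} is a finite sequence of consecutive leaves in an itinerary. It is an edge path in the trivalent tree dual to the triangles of a lift of $Y$, and it is described by an initial triangle and a reduced word in $x,y,z$. A path is a {\em spiral} if it always turns the same way, that is, if it uses at most two letters. Every other path contains a {\em zigzag}, meaning a path of length three that is not a spiral. We choose the leaves so that a line approaching a cuff follows an infinite spiral turning left.

Similarly, a {\em chain} is a finite sequence of successive cuffs in an itinerary. A chain of length two is an {\em arc}. It corresponds to a bi--infinite path that spirals out to a cuff in both directions.

For a path or chain $u$, let $[u]$ be the box of lines that cross all its members. Given a multicurve $\gamma$, we write $m(u)=\gamma[u]$. This number is finite when $u$ is a nonspiral path or a chain of length at least two. Paths and chains will be counted up to reversal and the action of $\Gamma$. Since $\Gamma$ is torsion--free, no nontrivial element preserves a path, or a chain of length at least two, even with reversal allowed.

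We will use two elementary properties of itineraries.
\begin{enumerate}
\item[(I1)]
Suppose segments of itineraries are joined, without backtracking, into a closed loop that contains a zigzag. Then the result is the itinerary of a closed geodesic, possibly imprimitive. Indeed, a lift of the loop crosses a nested family of leaves, and the axis with the same endpoints crosses the same ones.
\item[(I2)]
If two lifts of curves cross, and neither is a cuff, then their itineraries overlap. The overlap of two distinct lifts begins and ends at a triangle, and the turns made in these two triangles decide whether the lifts cross.
\end{enumerate}

\head{Tables.}
The {\em table} of a path or chain $u$ is the matrix $(m(aub))$, where $a$ and $b$ run over the one--step extensions at its two ends, ordered from left to right. Its row and column sums are $m(au)$ and $m(ub)$. The number of crossing pairs of lines that separate at both ends of $u$ is
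\[
 \cross(u)=\sum_{a<a',\ b>b'}m(aub)\,m(a'ub') .
\]
The table of a path has the form $\left(\begin{smallmatrix}A&B\\C&D\end{smallmatrix}\right)$, and then $\cross(u)=BC$.

\head{Coordinates.}
Normalize a lift of the cuff $\alpha$ to be the line from $0$ to $\infty$. For a current $\mu$ and $\xi<0<\xi'$, put
\begin{equation}
\label{eq:BC}
 B_\mu(\xi,\xi')=\mu\bigl((\xi,0)\times(\xi',\infty)\bigr),\qquad
 C_\mu(\xi,\xi')=\mu\bigl((-\infty,\xi)\times(0,\xi')\bigr).
\end{equation}
On each side choose a leaf asymptotic to this cuff, and let $\xi_-<0<\xi_+$ be the other endpoints of these leaves. The vector $v(\mu)$ has entries
\[
 n_\alpha=i(\mu,\alpha)\qquad\text{and}\qquad t_\alpha=B_\mu(\xi_-,\xi_+)-C_\mu(\xi_-,\xi_+) .
\]
It is linear in $\mu$. The Dehn twist about $\alpha$ changes $t_\alpha$ by $\pm n_\alpha$ and fixes the other coordinates. For a multicurve, $v(\gamma)$ is a sum of contributions from its crossings with the cuffs, and each contribution is determined by the two maximal spirals adjacent to that crossing.

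For $\mu=L_X$ we find $n_\alpha=\ell_X(\alpha)$ and $t_\alpha=\log|\xi_-/\xi_+|$. Up to sign and a function of the lengths, $t_\alpha$ is the Fenchel--Nielsen twist. By Wolpert's formula \cite{Wo}, the map $X\mapsto v(L_X)$ is a homeomorphism from Teichm\"uller space to $\mathbb R_+^d\times\mathbb R^d$ that takes $dX$ to Lebesgue measure. When $d=0$, the vector $v$ is empty and there are no chains.

\head{Partitions.}
Let $(q)_m=\prod_{j=1}^m(1-q^j)$ for $0\le m\le\infty$, and let $\bar p(k)=\sum_{j\le k}p(j)$. The Hardy--Ramanujan--Meinardus formula \cite[Theorem 6.2]{An} gives
\begin{equation}
\label{eq:HR}
 \bar p(k)\sim\frac{p(k)}{\eps}\sim\Bigl(\frac{\eps}{2\pi}\Bigr)^{3|\chi|/2}\frac{e^T}{\sqrt{2\pi T}} .
\end{equation}
For $q=e^{-\eps}$ we also have $(q)_\infty\sim\sqrt{2\pi/\eps}\,e^{-\pi^2/6\eps}$. It follows that
\begin{equation}
\label{eq:local}
 p(j)\,q^j\,(q)_\infty^{3|\chi|}\sim\eps/\sqrt{2\pi T}\qquad\text{when }j=k+O(1/\eps),
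\end{equation}
and that the left side is $O(\eps/\sqrt T)$ for all $j$.

\section{Exact enumeration}
\label{sec:exact}

In this section we construct, for $0<q<1$ and admissible $v$, a random multicurve with coordinates $v$ and law
\begin{equation}
\label{eq:Q}
 \bQ_v(\gamma)=(q)_\infty^{3|\chi|}\,q^{I(\gamma)} .
\end{equation}
Theorem \ref{thm:exact} says precisely that these numbers sum to one.

\head{Random tables.}
Given row sums $r_a$ and column sums $r'_b$ with total $m$, a {\em random table} takes the value $(m_{ab})$ with probability
\begin{equation}
\label{eq:table}
 q^{\cross}\ \frac{\prod_a(q)_{r_a}\prod_b(q)_{r'_b}}{(q)_m\prod_{a,b}(q)_{m_{ab}}} .
\end{equation}
We need three variants. In a $2\times2$ table we may have $A=\infty$, with $B+D$ and $C+D$ given; or $A=D=\infty$, with $B-C$ given. The same formula applies in both cases.

The third variant is the table of a cuff $\alpha$. It is infinite and periodic, and we prescribe $t_\alpha$ as well as the row and column sums. Here $\cross$ and the products are taken over one period, and $(q)_m$ is replaced by $1-q^{n_\alpha}$. In every case the probabilities sum to one (Lemma \ref{lem:norm}).

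\head{Inside a pair of pants.}
A {\em system} $\eta$ in $Y$ is a finite sum of arcs and nonperipheral curves of $Y$. It determines $m(u)$ for each nonspiral path $u$. In tables we adopt the convention that
\[
 m(u)=\infty\quad\text{when $u$ is a spiral.}
\]
This affects only the entries $A$ and $D$. Thus $I(\eta)=\sum_u\cross(u)$, summed over all paths, counts the crossing pairs of lifts whose overlap is finite.

Let $s_e=B_e-C_e$, where $B_e$ and $C_e$ are the values of $m$ on the two zigzags centered on the leaf $e$, and $B_e$ belongs to the one that turns right and then left. A maximal left spiral can start only at a zigzag of the first kind, and stop only at one of the second kind. Let $e,e'$ be the leaves that run to the $i$th end of $Y$. Comparing starts and stops, we find that the number of endpoints of $\eta$ there is
\begin{equation}
\label{eq:flux}
 n_i=s_e+s_{e'} .
\end{equation}
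The same count applies to $L_X$, with $n_i$ replaced by the length of the $i$th end.

Now let $n_1,n_2,n_3\ge0$ have even sum, with $n_i=0$ at a cusp. Then (\ref{eq:flux}) determines integers $s_x,s_y,s_z$. Choose the table of each leaf $e$ at random, with $A=D=\infty$ and $B-C=s_e$. This defines $m$ on paths of length three. For $r=2,3,\ldots$ in turn, choose the tables of the paths of length $r$ independently at random, using the row and column sums already known. This defines $m$ on paths of length $r+2$.

\begin{prop}
\label{prop:pants}
Almost surely, $m$ comes from a unique system with $n_i$ endpoints at the $i$th end of $Y$. Each such system $\eta$ occurs with probability
\[
 (q)_\infty^3\,q^{I(\eta)}\Big/\prod_{\text{arcs }a}(q)_{m(a)} .
\]
\end{prop}

\head{Proof.}
Let $\Pi_r$ be the product of $(q)_{m(u)}$ over the nonspiral paths of length $r$, so $\Pi_2=1$. Let $I_r$ be the sum of $\cross(u)$ over the paths of length at most $r$. The first step has probability $(q)_\infty^3q^{I_1}/\Pi_3$. Each path of length $r+1$ serves twice as a row or column, and the factors $(q)_\infty$ from spirals cancel. So for $r\ge2$, the $r$th step has probability
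$q^{I_r-I_{r-1}}\,\Pi_{r+1}^2/(\Pi_r\Pi_{r+2})$.
The first $r$ steps together have probability
\begin{equation}
\label{eq:tele}
 (q)_\infty^3\,q^{I_r}\,\Pi_{r+1}/\Pi_{r+2} .
\end{equation}

Any outcome $m$ defines an invariant, integer--valued measure on the bi--infinite paths that contain a zigzag. It is finite on the paths through each zigzag, so it is a sum of atoms. Modulo $\Gamma$, there are only finitely many pairs consisting of an atom and a zigzag on it. Hence each atom is either periodic, or consists of a finite {\em core} between two infinite spirals. In particular there are only countably many outcomes, and the probability of each is the limit of (\ref{eq:tele}).

We claim that for large $r$, $\Pi_{r+2}/\Pi_{r+1}=\prod(q)_{m(a)}$, where $a$ runs over the nonperiodic atoms. Let $K$ exceed all periods and the lengths of all cores. A long nonspiral path $u$ with $m(u)>0$ is of one of three kinds.
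\begin{itemize}
\item It lies on a periodic atom. The contribution of these paths to $\Pi_r$ is independent of $r$.
\item It has a spiral longer than $K$ at just one end. Prolonging that spiral does not change $m(u)$, so this contribution is also independent of $r$.
\item It has such a spiral at both ends. Then $u$ lies on a unique atom $a$, and $m(u)=m(a)$. Each $a$ carries one more path of this kind when $r$ increases by one.
\end{itemize}
The claim follows.

Finally, suppose $n_i^+$ ends of atoms spiral to the left around the $i$th end of $Y$, and $n_i^-$ spiral to the right. The count behind (\ref{eq:flux}) gives $n_i^+-n_i^-=n_i$. If both numbers are positive, then $BC>0$ for infinitely many spirals. In that case $I_r\to\infty$, and the outcome has probability zero. In the remaining outcomes $n_i^-=0$ and $n_i^+=n_i$, and these are exactly the required systems.
\qed

\head{Across the cuffs.}
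Choose a system $\eta_Y$ in each pair of pants, independently, as above. This defines $m$ on chains of length two. Next choose the periodic table of each cuff $\alpha$ at random, with the given $t_\alpha$. Then choose the tables of the chains of length $2,3,\ldots$ in turn. Finally add $j_\alpha$ copies of each cuff, where $j_\alpha=j$ with probability $(1-q^{n_\alpha})q^{jn_\alpha}$.

\head{Proof of Theorem \ref{thm:exact}.}
As before, $m$ defines a sum of atoms on bi--infinite chains. Modulo $\Gamma$ there are finitely many pairs consisting of an atom and an arc on it, so every atom is periodic. Together with the closed curves in the $\eta_Y$ and the copies of the cuffs, these atoms form a multicurve $\gamma$ with $v(\gamma)=v$. Every such $\gamma$ arises from exactly one sequence of choices.

Now let $\Pi_r$ and $I_r$ be defined using chains. The systems contribute the factor $(q)_\infty^{3|\chi|}q^{\sum I(\eta_Y)}/\Pi_2$ to the probability of $\gamma$. The tables of the cuffs and the numbers $j_\alpha$ together contribute $q^{I_1+\sum j_\alpha n_\alpha}\,\Pi_2^2/\Pi_3$. The later steps telescope as before, and after $r$ of them we have
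\[
 (q)_\infty^{3|\chi|}\ q^{\sum I(\eta_Y)+\sum j_\alpha n_\alpha+I_r}\ \Pi_{r+1}/\Pi_{r+2} .
\]
For large $r$ we have $\Pi_{r+1}=\Pi_{r+2}$, by periodicity. If two lifts of $\gamma$ cross, then either one of them is a cuff, or they have a maximal chain in common, or they have a finite overlap within one pair of pants. So for large $r$ the exponent of $q$ is $I(\gamma)$. This proves (\ref{eq:Q}), and the theorem follows by comparing coefficients.
\qed

\section{Limit shapes}
\label{sec:limit}

In this section we show that a random multicurve with given coordinates is close to a Liouville current. From now on $k\to\infty$ and $q=e^{-\eps}$. An event is {\em almost certain} if it fails with probability $O(\eps^j)$ for every $j$. A random quantity converges almost certainly if it almost certainly lies in each fixed neighborhood of its limit.

\head{Weights.}
A {\em cutoff} is a positive, nonincreasing function $\Psi(s)\le\min(1,e^{-2s})$ on $\mathbb R$ whose logarithm is Lipschitz. Let $\Psi$ be either a cutoff or the indicator function of $\{0\}$, and put
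\[
 W(\gamma)=\Psi\bigl(\eps(I(\gamma)-k)\bigr).
\]
Let $\bP_v$ be the probability measure proportional to $W$ on the multicurves with coordinates $v$. By Theorem \ref{thm:exact}, its normalizing constant does not depend on $v$. By (\ref{eq:local}) we have $\bP_v\le K\eps^{-3/2}\bQ_v$, so an event that is almost certain for $\bQ_v$ is almost certain for $\bP_v$. Moreover $I(\gamma)\le k+k^{3/4}$ almost certainly for $\bP_v$.

\begin{theorem}
\label{thm:limit}
If $\eps v\to v(L_X)$, then $\eps\gamma\to L_X$ almost certainly for $\bP_v$.
\end{theorem}

We follow the construction of $\bQ_v$, beginning with paths.

\begin{lemma}
\label{lem:paths}
Let $L$ be the Liouville current of a metric with cuff lengths $\eps n_\alpha$. Almost certainly, and uniformly in $v$, every nonspiral path $u$ of length $r\le\log T$ satisfies
\[
 |\eps\, m(u)-L[u]|\le K^r\eps^{1/3} .
\]
\end{lemma}

\head{Proof.}
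By (\ref{eq:flux}), the numbers $\eps s_e$ agree with the corresponding numbers for $L$. The tables of $L$ satisfy (\ref{eq:cross}), and their infinite entries are exactly the spirals. So by Lemma \ref{lem:conc}, each step multiplies the error by a bounded factor and adds $O(\eps^{1/3})$, except with probability $2\exp(-\eps^{-1/3})$ for each table. The number of tables involved is polynomial in $T$.
\qed

\begin{lemma}
\label{lem:chains}
If $\eps v\to v(L_X)$, then $\eps\,m(u)\to L_X[u]$ almost certainly, for each chain $u$ of length at least two.
\end{lemma}

\head{Proof.}
Write $L=L_X$. First let $a$ be an arc, and let $a_r$ be the path formed by its core and $r$ more leaves at each end. A line in $[a_r]-[a]$ follows one of the two left spirals for at least $r$ steps and later turns right. Hence
\[
 0\le m(a_r)-m(a)\le2\sum m(w),
\]
where $w$ runs over the boundedly many paths that consist of a left spiral of length $r$ followed by a right turn. As $r\to\infty$ we have $L[w]\to0$ and $L[a_r]\to L[a]$. So Lemma \ref{lem:paths} gives the result for arcs.

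Almost every line crosses infinitely many cuffs in both directions. So the numbers $L[a]$, for the arcs that leave one side of $\alpha$, add up to $\ell_X(\alpha)=\lim\eps n_\alpha$. Since the terms and their total both converge, every partial sum of the $\eps\,m(a)$ converges as well.

Next let $\xi<0<\xi'$ be endpoints of cuffs adjacent to a lift of $\alpha$, and consider the boxes (\ref{eq:BC}). The number $B_\gamma-C_\gamma$ differs from $t_\alpha$ by finitely many such partial sums. Thus $\eps(B_\gamma-C_\gamma)\to B_L-C_L$. By Lemma \ref{lem:affine}, $e^{-\eps B_\gamma}+e^{-\eps C_\gamma}\to1$. Bonahon's relation now forces $\eps B_\gamma\to B_L$. Each entry in the table of $\alpha$ is an alternating sum of four values of $B_\gamma$, so the result holds for chains of length three.

Finally, suppose the result holds up to length $r+1$, and let $u$ have length $r\ge2$. The row sums, column sums and total of the table of $u$ converge, and hence so do the partial sums of rows and of columns. Cut the table at an endpoint of a cuff on each side, and merge it into a $2\times2$ table. This is again a random table (Lemma \ref{lem:norm}), so it converges to the table of $L$ by (\ref{eq:cross}) and Lemma \ref{lem:conc}. Alternating sums give the result for length $r+2$.
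\qed

\head{Proof of Theorem \ref{thm:limit}.}
By the two lemmas, it suffices to prove a deterministic statement. Let $\mu_j$ be currents such that $\mu_j[u]\to L_X[u]$ for all the paths and chains above, and such that $\limsup i(\mu_j,\mu_j)\le i(L_X,L_X)$; see (\ref{eq:LL}). We must show $\mu_j\to L_X$.

The chains through a given cuff give finer and finer partitions of almost all the lines that cross it. (When $d=0$, use the paths through a leaf.) It follows that $\liminf\mu_j(U)\ge L_X(U)$ for every open set $U$.

Every line has a neighborhood $U$ whose lines cross all the lines of some open set $V$, inside a small disk that embeds in $S$. Then $\mu_j(U)\mu_j(V)\le i(\mu_j,\mu_j)$, so $\mu_j(U)$ is bounded. Thus the sequence is precompact. Any limit $\mu$ satisfies $\mu\ge L_X$ and $i(\mu,\mu)\le i(L_X,L_X)$. Hence $i(\mu-L_X,L_X)=0$, and $\mu=L_X$.
\qed

\section{Surgery}
\label{sec:surgery}

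In this section and the next we count the connected curves with given coordinates.

\begin{theorem}
\label{thm:conn}
Let $N_v(k)$ be the number of curves with $v(\gamma)=v$ and $I(\gamma)\le k$, where $v$ is admissible.
\begin{enumerate}
\item[(a)] For each $\Lambda$ we have $N_v(k)=O(\bar p(k)/\sqrt T)$, uniformly for $\eps n_\alpha\le\Lambda$.
\item[(b)] If $\eps v\to v(L_X)$, then $N_v(k)\sim\bar p(k)\sqrt{\pi\kappa(X)/4T}$.
\end{enumerate}
\end{theorem}

\head{Overview.}
We will cut $\gamma$ at places where any two loose ends can be rejoined at little cost in $I(\gamma)$. If there were no cost, the ends would be matched uniformly at random. Small costs could still accumulate, so we reveal the matching in an order that makes their effect summable.

Fix $\Lambda$ and a cutoff $\Psi$, assume $\eps n_\alpha\le\Lambda$, and let $\gamma$ have law $\bP_v$.

\head{Junctions.}
Choose a triangle in one pair of pants, and consider the closed paths $\tau=zyxzyx$ and $\sigma=xy$ based there. Let
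\[
 u_r=\tau^{-r}\sigma\tau^r=(xyz\cdots xyz)\,xy\,(zyx\cdots zyx).
\]
Its reverse is $\tau^{-r}\sigma^{-1}\tau^r$, so it looks the same from both ends. Fix $R\ge1$. A {\em junction} is an occurrence of $u_R$, in either direction. We write $\nu(\beta)$ for the number of junctions on $\beta$.

With respect to the cyclic order of $x,y,z$, a junction ascends to a single peak at the letter $z$ and then descends. The direction in which this leaf is crossed distinguishes $u_R$ from its reverse. Therefore distinct junctions never share two consecutive letters. Note also that no occurrence of $\tau^{\pm1}$ meets the $\sigma$ in a junction.

Deleting $\sigma$ from every junction cuts the components with $\nu>0$ into {\em pieces}. Read from either end, a piece begins with $\tau^r$ for some largest $r\ge R$, which we call the {\em depth} of that end. Label the pieces. A {\em gluing} is a partition of their ends into ordered pairs, each pair being joined by $\sigma$.

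By (I1), each gluing produces a collection of closed geodesics, possibly imprimitive. We call these {\em loops}, and we also count each component without junctions as a loop. Replacing a loop $\beta^i$ by $i\beta$, we obtain a multicurve. It has the same pieces and the same coordinates as $\gamma$.

Every multicurve with these pieces comes from the same number of gluings. Indeed, let $G$ be the group that permutes identical pieces. The gluings with $a_i(\beta)$ loops equal to $\beta^i$ form one $G$--orbit, of size
\begin{equation}
\label{eq:cycles}
 |G|\Big/\prod_{\beta}\prod_i i^{a_i(\beta)}a_i(\beta)! .
\end{equation}
By Cauchy's formula for the cycle type of a permutation, these sizes add up to $|G|$ when the multiplicities $\sum_i i\,a_i(\beta)$ are fixed.

Given $\gamma$, we choose one of its gluings uniformly at random. Conditional on the pieces and on the components without junctions, each gluing then has probability proportional to $W$. These data also determine the numbers $m(\tau^r)$.

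\begin{lemma}
\label{lem:swap}
Suppose $\gamma'$ is obtained from $\gamma$ by exchanging two ends at different junctions, and all four ends at these junctions have depth at least $r$. Then $|I(\gamma)-I(\gamma')|\le4\,m(\tau^r)$.
\end{lemma}

\head{Proof.}
Let $\mu$ be any multicurve. Crossings that involve a cuff contribute equally to $i(\mu,\gamma)$ and $i(\mu,\gamma')$. By (I2), every other crossing corresponds to a segment $w$ of a loop together with a line of $\mu$ that overlaps the loop exactly in $w$. Whether they cross is decided by $w^+$, the extension of $w$ by one leaf at each end.

Consider the segments for which $w^+$ avoids the two altered copies of $\sigma$, or lies in the copy of $u_r$ around one of them. These occur equally in $\gamma$ and $\gamma'$. Any other $w$ contains one of the four copies of $\tau^r$ at the two junctions, and each copy lies in at most $\mu[\tau^r]$ overlaps. Hence
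\[
 |i(\mu,\gamma)-i(\mu,\gamma')|\le4\mu[\tau^r].
\]
Now take $\mu=\gamma+\gamma'$.
\qed

Suppose part of the gluing has been revealed. Each remaining free end $e$ is then connected, through pieces and revealed junctions, to another free end $e^*$. Joining $e$ to $e^*$ closes a loop.

\begin{lemma}
\label{lem:odds}
Suppose $2j\ge4$ ends are free, all of depth at least $r$. Then the conditional odds that a given free end $e$ is joined to $e^*$ are
\[
 \exp\bigl(O(\eps\,m(\tau^r))\bigr):(2j-2).
\]
\end{lemma}

\head{Proof.}
Let $f$ be one of the other $2j-2$ free ends. Exchanging $f$ and $e^*$ is a bijection between the completions that join $e$ to $e^*$ and those that join $e$ to $f$. By Lemma \ref{lem:swap}, it changes $\log W$ by $O(\eps\,m(\tau^r))$.
\qed

\head{Active junctions.}
Fix $\theta>0$, and declare each junction {\em active}, independently, with probability $1-e^{-\theta}$. Let $H$ be the event that every loop has an active junction. With $L$ as in Lemma \ref{lem:paths}, put
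\[
 \rho=L[u_R]/(\pi^2|\chi|).
\]

\begin{prop}
\label{prop:long}
For $k$ large, uniformly in $v$, we have
\[
 \bP_v(\gamma\text{ is a curve})=e^{O(Re^{-cR})}\ \bP_v(H)\ \sqrt{\frac{\pi}{4(1-e^{-\theta})\rho T}}\ +\ O(1/T).
\]
The constants in the exponent do not depend on $R$ or $\theta$.
\end{prop}

\head{Proof.}
The cuff lengths lie in $[0,\Lambda]$. So the distance between the first and last leaves of $\tau^r$, or of $u_r$, is comparable to $r$. Thus $L[\tau^r]\le Ke^{-cr}$ and $L[u_r]\ge e^{-Kr}$.

Let $M$ be the number of active junctions, and let $M_r$ be the number of those with both ends of depth at least $r$. Put $r_1=\lfloor\sqrt{\log T}\rfloor$. By Lemma \ref{lem:paths} and Chernoff's bound, almost certainly $M\sim(1-e^{-\theta})\rho T$ and
\begin{equation}
\label{eq:good}
 \eps\,m(\tau^r)\le Ke^{-cr}\quad\text{and}\quad M_r\ge e^{-Kr}M\qquad\text{for }R\le r\le r_1 .
\end{equation}
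Here $c$ and $K$ depend only on $S$ and $\Lambda$.

Reveal everything except the way the $2M$ ends at active junctions are paired. This determines $M$ and the event $H$, and the remaining pairing still has law proportional to $W$. Now repeatedly take a free end of {\em least} depth and reveal its junction. Given $H$, we obtain a single loop if and only if no loop closes before the last step.

Let $r(j)$ be the largest $r\in[R,r_1]$ with $j\le e^{-Kr}M$, or $R$ if there is none. The junctions are revealed in order of their smaller depth. So if (\ref{eq:good}) holds and $j$ junctions remain, all free ends have depth at least $r(j)$. By Lemma \ref{lem:odds}, whenever the revealed data are compatible with (\ref{eq:good}), the probability that no loop closes at this step is
\[
 \frac{2j-2}{2j-1}\,\exp\bigl(O(e^{-cr(j)}/j)\bigr).
\]
The other histories have negligible total probability, even after summing over $j$ and over the $O(T)$ relevant values of $M$. It remains to multiply these factors. We have
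\[
 \prod_{j=2}^M\frac{2j-2}{2j-1}\sim\sqrt{\frac{\pi}{4M}}
 \qquad\text{and}\qquad
 \sum_{j\le M}\frac{e^{-cr(j)}}{j}=O\bigl(Re^{-cR}+e^{-cr_1}\log T\bigr),
\]
and $e^{-cr_1}\log T\to0$. This proves the stated estimate for the probability of a single loop.

A single loop is a curve unless $\gamma=i\beta$ with $i\ge2$. In that case $i\le m(u_R)$, and $m(u_R)=O(T)$ almost certainly. By Theorem \ref{thm:exact}, the $\bQ_v$--probability that $\gamma$ is divisible by a given $i\ge2$ is at most $\bigl((q)_\infty/(q^4)_\infty\bigr)^{3|\chi|}=O(e^{-cT})$. So this case is negligible.
\qed

\section{Short loops}
\label{sec:short}

In this section we compute $\bP_v(H)$ and complete the proof of Theorem \ref{thm:conn}. Assume $\eps v\to v(L_X)$. Write $\ell=\ell_X$ and $L=L_X$, and let $\rho$ denote its limiting value. Constants may now depend on $X$ and $R$. Define
\[
 E(\theta)=\prod_{\text{curves }\beta}\bigl(1-e^{-\ell(\beta)-\theta\nu(\beta)}\bigr).
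\]

\begin{prop}
\label{prop:H}
We have $\bP_v(H)\to E(\theta)$ as $k\to\infty$.
\end{prop}

\begin{prop}
\label{prop:zeta}
We have $E(\theta)\sim\sqrt{\kappa(X)\rho\theta}$ as $\theta\to0$.
\end{prop}

\head{Splicing.}
Curves without junctions are handled by inserting one. For each zigzag $\zeta$, choose a closed itinerary $\omega_\zeta$ that starts and ends in the middle of $\zeta$ and passes through a junction. It exists by (I1) and the ergodicity of the geodesic flow.

Let $\beta$ be a curve, other than a cuff, with $\nu(\beta)=0$. Choose a zigzag $\zeta$ on $\beta$ and splice in $\omega_\zeta$ there, to obtain a loop $\beta^*$. No maximal spiral is altered. So for some constant $J_0$ we have
\begin{equation}
\label{eq:splice}
 v(\beta^*)=v(\beta)+v(\omega_\zeta),\qquad 1\le\nu(\beta^*)\le J_0,\qquad\ell(\beta^*)\le\ell(\beta)+O(1).
\end{equation}
The map from $\beta$ to the curve underlying $\beta^*$ is $O(1)$--to--one, since the inserted segment can be located from one of the junctions.

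\begin{lemma}
\label{lem:tight}
For each $\delta>0$ there is a finite set of curves $F$ such that, for large $k$ and with probability at least $1-\delta$, every loop without an active junction is a power of a curve in $F$.
\end{lemma}

\head{Proof.}
Let $m=m(u_R)$ be the number of pieces. Almost certainly $m\sim\rho T$ and $\eps\,m(\tau^R)=O(1)$. Follow the loop through a given piece, revealing one junction at a time. By Lemma \ref{lem:odds}, for each $j\le m/2$,
\begin{equation}
\label{eq:short}
 \text{the loop has exactly $j$ junctions with probability $O(1/m)$.}
\end{equation}
We distinguish three kinds of loop.

(1) {\em Many junctions.} By (\ref{eq:short}), the expected number of loops with more than $J$ junctions, none of them active, is $O(\sum_{j>J}e^{-\theta j})+o(1)$. Fix $J\ge J_0$ so that this is small.

(2) {\em Between $1$ and $J$ junctions.} By recurrence, almost every line through $u_R$ meets another junction in each direction. The lines that follow a given piece and its two junctions form an open set. So by Theorem \ref{thm:limit}, for any $\delta'>0$ there is a finite list that almost certainly accounts for all but $\delta'm$ of the pieces. By (\ref{eq:short}), the expected number of loops with at most $J$ junctions that use an unlisted piece is $O(J\delta')$. Only finitely many loops with at most $J$ junctions can be made from the list.

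By (\ref{eq:cycles}), each curve with $\nu>0$ that occurs in $\gamma$ gives on average one loop that runs once around it. So we have also shown the following. Off a negligible event, the expected number of distinct components of $\gamma$ with $1\le\nu\le J_0$ that lie outside a suitable finite set $F'$ is as small as we wish.

(3) {\em No junctions.} We may assume $\eps\gamma$ lies in a fixed small neighborhood of $L$. If $\beta$ is a component as in (\ref{eq:splice}), put $\gamma^*=\gamma-\beta+\beta^*$. It is obtained from $\gamma$ by attaching a loop of bounded length in a fixed compact part of $X$. Hence $I(\gamma^*)\le I(\gamma)+O(T)$, and $W(\gamma)\le KW(\gamma^*)$.

Choose $F$ to contain the cuffs and every $\beta$ for which $\beta^*$ is a power of a curve in $F'$. Summing over $\beta\notin F$, we bound the probability that $\gamma$ has such a component by a constant times the expectations in (2), taken for the finitely many measures $\bP_{v+v(\omega_\zeta)}$. The negligible events cause no harm, since $\gamma^*$ has only $O(T)$ junctions.
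\qed

\head{Proof of Proposition \ref{prop:H}.}
By Theorem \ref{thm:exact} and (\ref{eq:local}), the law of $\eps(I(\gamma)-k)$ converges to the density proportional to $e^s\Psi(s)$. For a fixed multicurve $\beta$, Theorem \ref{thm:limit} gives
\[
 \eps\bigl(I(\gamma+\beta)-I(\gamma)\bigr)=\eps\, i(\gamma,\beta)+\eps I(\beta)\to\ell(\beta).
\]
By bounded convergence, it follows that
\[
 \bP_v(\gamma\text{ contains }\beta)=\bE_{v-v(\beta)}\left[\frac{W(\gamma+\beta)}{W(\gamma)}\right]
 \to\frac{\int e^s\Psi(s+\ell(\beta))\,ds}{\int e^s\Psi(s)\,ds}=e^{-\ell(\beta)} .
\]
So the multiplicities of the curves in any finite set become independent geometric variables.

A curve $\beta$ with $\nu(\beta)=0$ is therefore absent with limiting probability $1-e^{-\ell(\beta)}$. If $\nu(\beta)>0$, then by (\ref{eq:cycles}) the numbers of loops $\beta^i$ become independent Poisson variables with means $e^{-i\ell(\beta)}/i$. All these loops have an active junction with limiting probability
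\[
 \exp\Bigl(-\sum_{i\ge1}e^{-i\ell(\beta)-i\theta\nu(\beta)}/i\Bigr)=1-e^{-\ell(\beta)-\theta\nu(\beta)} .
\]
Lemma \ref{lem:tight} allows us to pass from finite products to $E(\theta)$.
\qed

\head{Proof of Proposition \ref{prop:zeta}.}
For $s>1$ we have $\prod_\beta(1-e^{-s\ell(\beta)})^2=Z_X(s)/Z_X(s+1)$, which is asymptotic to $\kappa(X)(s-1)$ as $s\to1$. Taking $s=1+\rho\theta$, we see that it suffices to prove
\begin{equation}
\label{eq:diff}
 \sum_\beta e^{-\ell(\beta)}\,\bigl|e^{-\theta\nu(\beta)}-e^{-\theta\rho\ell(\beta)}\bigr|\to0\qquad\text{as }\theta\to0 .
\end{equation}

The junctions define a cross--section of the geodesic flow. By (\ref{eq:LL}) and Kac's formula, its mean return time is $1/\rho$. Fix a lift of $u_R$, and for a line in $[u_R]$ let $s_j$ be the time taken to reach the $j$th following junction. By the ergodic theorem, $\rho s_j/j\to1$ in $L^1([u_R],L)$.

A curve $\beta$ with $\nu(\beta)=j\ge1$ has $j$ lifts in $[u_R]$. Let $h$ generate the stabilizer of one of them, in the forward direction. The lines that cross both $u_R$ and $hu_R$ form a box of measure at least $ce^{-\ell(\beta)}$. On this box the $j$th following junction is $hu_R$, and $s_j=\ell(\beta)+O(1)$. For fixed $j$ these boxes are therefore disjoint. It follows that $\sum_{\nu(\beta)=j}e^{-\ell(\beta)}=O(1/j)$, and that
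\[
 \Delta_j=\sum_{\nu(\beta)=j}e^{-\ell(\beta)}\,|j-\rho\ell(\beta)|
 \le\frac Kj\int_{[u_R]}\bigl(|j-\rho s_j|+1\bigr)\,dL\to0
\]
as $j\to\infty$. Since $\ell(\beta)\ge c\nu(\beta)$, the terms of (\ref{eq:diff}) with $\nu(\beta)\ge1$ add up to at most $\sum_j\theta e^{-c\theta j}\Delta_j$. This tends to zero with $\theta$.

By (\ref{eq:splice}) we also have $\sum_{\nu(\beta)=0}e^{-\ell(\beta)}<\infty$. So the remaining terms tend to zero by dominated convergence.
\qed

\head{Proof of Theorem \ref{thm:conn}.}
By Theorem \ref{thm:exact}, (\ref{eq:HR}) and (\ref{eq:local}), the multicurves with coordinates $v$ have total weight asymptotic to $\bar p(k)\int e^s\Psi(s)\,ds$. Part (a) follows from Proposition \ref{prop:long}, with $R=\theta=1$ and $\Psi=\Psi_0=\min(1,e^{-2s})$.

For (b), combine Propositions \ref{prop:long}, \ref{prop:H} and \ref{prop:zeta}. Let $k\to\infty$, then $\theta\to0$, and then $R\to\infty$. For every cutoff $\Psi$ we obtain
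\[
 \sum_{\text{curves with }v(\gamma)=v}W(\gamma)\ \sim\ \bar p(k)\sqrt{\frac{\pi\kappa(X)}{4T}}\int e^s\Psi(s)\,ds .
\]
For any $\delta>0$, the indicator function of $(-\infty,0]$ lies between $\Psi_1-\delta\Psi_0$ and $\Psi_2$, where $\Psi_1$ and $\Psi_2$ are cutoffs whose integrals against $e^s$ are within $\delta$ of $1$. This gives (b).
\qed

\section{Counting types}
\label{sec:types}

In this section we pass from coordinates to types and prove the main theorems. The first lemma prevents escape to infinity in moduli space; compare \cite[Theorem 1.2]{AS}.

\begin{lemma}
\label{lem:bers}
There is a constant $\Lambda_0$ such that every filling multicurve with $I(\gamma)\le k$ admits a pants decomposition with $\eps\,i(\gamma,\alpha)\le\Lambda_0$ for every cuff $\alpha$.
\end{lemma}

\head{Proof.}
Draw $\gamma$ with $I(\gamma)$ double points. The dual tiling by unit squares gives a flat cone metric on $S$ of area at most $k$, with the punctures among the vertices. By Bers' theorem, the conformally equivalent hyperbolic metric has a pants decomposition of bounded length. By the collar lemma, each cuff $\alpha$ has bounded extremal length (see \cite{Bu} for both results). So $\alpha$ has a representative of flat length $O(\sqrt k)$. Averaging over the parallel copies of $\gamma$ in the squares, we find that $i(\gamma,\alpha)$ is at most $\sqrt2$ times this length.
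\qed

We also note that
\begin{equation}
\label{eq:unif}
 i(\mu,\alpha)/\ell_X(\alpha)\to1\quad\text{as $\mu\to L_X$, uniformly over simple curves $\alpha$.}
\end{equation}
Indeed, simple geodesics stay in a compact part of $X$, and they can be cut into segments that range over a compact family. In particular $\gamma$ fills when $\eps\gamma$ is close to $L_X$.

\begin{lemma}
\label{lem:sym}
For almost every $X$, if $\eps v\to v(L_X)$, then $\Stab(\gamma)$ is almost certainly trivial.
\end{lemma}

\head{Proof.}
Suppose $\eps\gamma$ is close to $L_X$. By (\ref{eq:unif}), an element of $\Stab(\gamma)$ changes the lengths of simple curves on $X$ by a factor of at most two, so it lies in a fixed finite set. If $\eps\gamma$ is close enough, this element must fix $X$. For almost every $X$ the only nontrivial possibility is the hyperelliptic involution $\iota$, when $(g,n)=(1,1)$ or $(2,0)$ \cite{FM}.

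This involution preserves the cuffs and the set of leaves. It preserves no triangle, and hence no path of even length. So for large even $r$ we can find as many disjoint pairs $\{u,\iota u\}$ of nonspiral paths of length $r$ as we like. If $\iota\gamma=\gamma$, the two tables in each pair agree. Under $\bQ_v$ all these tables are independent, given the earlier steps. By Lemmas \ref{lem:paths} and \ref{lem:conc}, each pair agrees with conditional probability $O(\eps^{1/3})$, outside a negligible event.
\qed

\head{A partition of unity.}
Increase $\Lambda_0$ so that it exceeds the Bers constant of $S$. Choose a continuous function $\phi\ge0$ that equals $1$ on $[0,\Lambda_0]$ and vanishes beyond $\Lambda=\Lambda_0+1$. For each pants decomposition $P$, put
\[
 \phi_P(\mu)=\prod_{\alpha\in P}\phi(i(\mu,\alpha))\qquad\text{and}\qquad\psi_P=\phi_P\Big/\sum_{P'}\phi_{P'} .
\]
The denominator is finite and at least $1$ when $\mu=L_X$. The same is true when $\mu=\eps\gamma$ with $\gamma$ filling and $I(\gamma)\le k$, by Lemma \ref{lem:bers}. By (\ref{eq:unif}), $\psi_P$ is continuous at each $L_X$.

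\head{Proof of Theorems \ref{thm:main}, \ref{thm:multi} and \ref{thm:equi}.}
We treat two cases together:
\begin{itemize}
\item $\cA$ is the set of filling multicurves with $I=k$, $a(k)=p(k)$ and $w=1$; or
\item $\cA$ is the set of filling curves with $I\le k$, $a(k)=\bar p(k)\sqrt{\pi/4T}$ and $w=\sqrt\kappa$.
\end{itemize}
Let $P$ run over the finitely many types of pants decompositions. The Dehn twists about the cuffs generate a subgroup of $\Stab(P)$ of finite index $s_P$, with fundamental domain $0\le t_\alpha<n_\alpha$. For $f$ as in Theorem \ref{thm:equi}, unfolding gives
\begin{equation}
\label{eq:unfold}
 \sum_{\cA/\Mod(S)}f(\eps\gamma)=\sum_P\frac1{s_P}\sum_{v\,:\,0\le t_\alpha<n_\alpha}\ \
 \sum_{\gamma\in\cA\,:\,v(\gamma)=v}|\Stab(\gamma)|\,(f\psi_P)(\eps\gamma).
\end{equation}
In the same way,
\begin{equation}
\label{eq:unfold2}
 \int_\cM f(L_X)\,w(X)\,dX=\sum_P\frac1{s_P}\int_{0\le t_\alpha<n_\alpha}(f\psi_P)(L_X)\,w(X)\,dv(L_X).
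\end{equation}

The innermost sum in (\ref{eq:unfold}) vanishes unless $\eps n_\alpha\le\Lambda$ for all $\alpha$. Finite subgroups of $\Mod(S)$ have bounded order, so this sum is $O(a(k))$ by Theorems \ref{thm:exact} and \ref{thm:conn}(a). For almost every $X$, its ratio to $a(k)$ tends to $(f\psi_P)(L_X)\,w(X)$ whenever $\eps v\to v(L_X)$. This follows from Theorems \ref{thm:limit} and \ref{thm:conn}(b) and Lemma \ref{lem:sym}. Note that the exceptional events remain negligible among curves, which have probability of order $T^{-1/2}$. Theorem \ref{thm:conn} also shows that $\kappa$ is bounded on $\cM$.

The parity conditions on $v$ have rank $|\chi|-1$, because the graph dual to $P$ is connected. So the admissible vectors have density $2^{1-|\chi|}$. Bounded convergence and (\ref{eq:unfold2}) now give
\[
 \sum_{\cA/\Mod(S)}f(\eps\gamma)=2^{1-|\chi|}\eps^{-2d}\,a(k)\left(\int_\cM f(L_X)\,w(X)\,dX+o(1)\right).
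\]
Since $2^{1-|\chi|}\eps^{-2d}=2^g(k/\pi^2|\chi|)^d$, the first case proves Theorem \ref{thm:multi} and the first half of Theorem \ref{thm:equi}.

It remains to discard the curves that do not fill. There are finitely many simple types. Any other such curve fills one of finitely many types of proper subsurface $S'$, with $|\chi(S')|\le|\chi|$ and $d(S')<d$. By Theorem \ref{thm:multi} for $S'$, these curves account for $O(k^{d-1}\bar p(k))$ types, while the main term has order $k^{d-1/4}\bar p(k)$. This completes the proof of Theorem \ref{thm:equi}, and shows that
\[
 N(k)\sim2^g\left(\frac{k}{\pi^2|\chi|}\right)^d\bar p(k)\,\sqrt{\frac{\pi}{4T}}\int_\cM\sqrt{\kappa(X)}\,dX .
\]
Theorem \ref{thm:main} follows from (\ref{eq:HR}), since $\eps/2\pi=\sqrt{|\chi|/8k}$.
\qed

\appendix

\section{Appendix: Random tables}
\label{sec:app}

Here we prove the three facts about random tables used above.

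\head{Permutations.}
Let $\inv(w)$ be the number of inversions of a permutation or word $w$. By MacMahon's formula \cite[Ch.~3]{An}, the sum of $q^{\inv}$ over the words with letter multiplicities $m_1,\ldots,m_r$ is $(q)_{m_1+\cdots+m_r}/\prod(q)_{m_i}$. In particular, the sum over the permutations of $m$ letters is $(q)_m/(1-q)^m$.

A bijection $w$ of $\zed$ has {\em period} $n$ if $w(i+n)=w(i)+n$ for all $i$. For such a $w$, put
\[
 B(i,j)=|\{i'\le i:w(i')>j\}|,\qquad C(i,j)=|\{i'>i:w(i')\le j\}| .
\]
Then $B(i,j)-C(i,j)=t+i-j$ for an integer $t$, the {\em shift} of $w$. Let $c_i=|\{i'>i:w(i')<w(i)\}|$ and $\inv(w)=c_1+\cdots+c_n$.

Bj\"orner and Brenti \cite{BB} show that $w\mapsto(c_1,\ldots,c_n)$ is a bijection from the permutations of period $n$ and shift $0$ onto the sequences of nonnegative integers with at least one zero. By translation, the same holds for each shift. Hence the sum of $q^{\inv}$ over these permutations is $(1-q^n)/(1-q)^n$. Moreover, under the law proportional to $q^{\inv}$, the $c_i$ in any period are independent geometric variables, conditioned on an event of probability $1-q^n$.

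\begin{lemma}
\label{lem:norm}
Formula (\ref{eq:table}) and its three variants define probability measures. Merging adjacent rows or columns of a finite random table gives a random table.
\end{lemma}

\head{Proof.}
Cut the domain and range of a permutation into consecutive blocks of sizes $r_a$ and $r'_b$, and let $m_{ab}$ count the points sent from block $a$ to block $b$. A permutation with a given table is specified by a word in the column labels for each row, a word in the row labels for each column, and a permutation for each entry. Its inversions are those of these words and permutations, together with $\cross$ others. So the sum of $q^{\inv}$ over such permutations is
\[
 (1-q)^{-m}\,q^{\cross}\prod(q)_{r_a}\prod(q)_{r'_b}\Big/\prod(q)_{m_{ab}} .
\]
Thus (\ref{eq:table}) is the law of the table of a permutation chosen with weight $q^{\inv}$. This proves both assertions for finite tables. The two variants with infinite entries follow by dominated convergence.

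For the table of a cuff, number the ends of arcs on each side by $\zed$, so that the indices $i\le0$ correspond to the ends between $0$ and $\xi_\pm$. The same computation then applies, one period at a time, to permutations of period $n_\alpha$ and shift $t_\alpha$.
\qed

In the next two lemmas, $q=e^{-\eps}$ and $\eps$ is small.

\begin{lemma}
\label{lem:conc}
Let $A_0,B_0,C_0,D_0>0$ satisfy (\ref{eq:cross}), where $A_0$ and $D_0$ may be infinite. Consider a random $2\times2$ table with the same infinite entries. Suppose $\eps(B-C)$, $\eps(A+B)$ and $\eps(B+D)$, when finite, are within $\delta$ of $B_0-C_0$, $A_0+B_0$ and $B_0+D_0$. Then
\[
 |\eps B-B_0|\le\delta+3\eps^{1/3}
\]
with probability at least $1-2\exp(-\eps^{-1/3})$.

If moreover $\delta=O(\eps^{1/3})$ and $A_0,\ldots,D_0$ stay in a compact subset of $(0,\infty)$, then each single table has probability $O(\eps^{1/3})$.
\end{lemma}

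\head{Proof.}
The table is determined by $B$. Increasing $B$ by one multiplies its probability by
\[
 e^{\eps}\,\frac{(1-e^{-\eps A})(1-e^{-\eps D})}{(e^{\eps(B+1)}-1)(e^{\eps(C+1)}-1)} .
\]
Let $h=\eps^{1/3}$. If $\eps B\ge B_0+\delta+h$, then $\eps C\ge C_0+h$, $\eps A\le A_0$ and $\eps D\le D_0$. By (\ref{eq:cross}), the ratio is then at most $e^{-2h}$. In the same way, it is at least $e^{2h}$ if $\eps(B+1)\le B_0-\delta-h$. So moving either tail inward by $\lceil h/\eps\rceil$ steps multiplies its probability by at least $e^{2h^2/\eps}$. This gives the first assertion.

For the second, note that the most likely value of $\eps B$ is within $O(h)$ of $B_0$. In that range the ratio is $1+O(h)$, so the next $\lfloor1/h\rfloor$ values of $B$ have comparable probability.
\qed

\begin{lemma}
\label{lem:affine}
Let $w$ be chosen with weight $q^{\inv}$ among the permutations of period $n$ and a given shift, where $\eps n$ is bounded below. Then
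\[
 q^{B(i,j)}+q^{C(i,j)}\to1
\]
almost certainly as $\eps\to0$, for any $i$ and $j$ depending on $\eps$.
\end{lemma}

\head{Proof.}
Fix $j$ and drop it from the notation. Let $h=\lfloor\eps^{-1/2}\rfloor<n$. By the Dvoretzky--Kiefer--Wolfowitz inequality, almost certainly the proportion of $c_{i+1},\ldots,c_{i+h}$ that are less than $s$ is $1-q^s+o(1)$, uniformly over integers $s\ge0$.

Now $C(i'-1)-C(i')$ is $1$ if $w(i')\le j$ and $0$ otherwise, and $w(i')\le j$ if and only if $c_{i'}<C(i'-1)$. Over $h$ steps, $q^{C}$ changes by only $o(1)$. Hence
\[
 C(i)-C(i+h)=h\bigl(1-q^{C(i)}+o(1)\bigr).
\]
Conjugation by $i\mapsto1-i$ preserves $\inv$ and exchanges the roles of $B$ and $C$. So we also have
\[
 B(i+h)-B(i)=h\bigl(1-q^{B(i)}+o(1)\bigr).
\]
The two left sides add up to $h$, and the lemma follows.
\qed

\end{document}
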